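\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\erfc}{\operatorname{erfc}}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\dd}{\,\mathrm{d}}

\title{Optimality of Subcubes and Hamming Balls:\\ The Sharp Transition in the Noise Stability of Small Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The noise stability of a set $A\subseteq\{\pm1\}^n$ is $\P(\X\in A,\Y\in A)$, where $\X$ is uniform and $\Y$ arises from $\X$ by flipping each coordinate with probability $p$. We determine the maximal noise stability of sets of measure $\alpha$, over all dimensions, up to a factor $1+o(1)$ as $\alpha\to0$, uniformly in $p\in[0,\frac12]$. It is the larger of the values given by subcubes and by Hamming balls. For small $p$, the transition occurs at $p\log_2(1/\alpha)=\lambda_*\approx3.94$, the positive root of $e^{-\lambda}=\erfc\sqrt{\lambda\ln2}$. Below the transition the result is exact: the stability is at most $\alpha(1-p)^{\log_2(1/\alpha)}$, with equality only for subcubes. This extends the edge-isoperimetric inequality to positive noise, in the largest possible range to first order. It also shows that outputting the first $k$ bits is exactly optimal for extracting $k\le(\lambda_*-o(1))/p$ common random bits. The proofs use random restrictions and a comparison with product measures, and need no computer assistance.
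\end{abstract}

\section{Introduction}

Let $\mu$ be the uniform measure on $\{\pm1\}^n$ and let $\rho\in[0,1]$. Draw $\X$ from $\mu$, and form $\Y$ by flipping the coordinates of $\X$ independently with probability $p=\frac{1-\rho}2$. Write $T_\rho f(\mathbf x)=\E[f(\Y)\mid\X=\mathbf x]$.

\begin{definition}
For a nonempty set $A\subseteq\{\pm1\}^n$, let $S_p(A):=\P(\Y\in A\mid\X\in A)$. For a dyadic rational $\alpha\in(0,1]$, the \emph{maximal noise stability} at measure $\alpha$ is
\[
\mathbf S_\rho(\alpha):=\sup_{n}\ \max_{A\subseteq\{\pm1\}^n:\ \mu(A)=\alpha}\P(\X\in A,\Y\in A).
\]
\end{definition}

Determining $\mathbf S_\rho(\alpha)$ is the basic case of the $\Phi$-stability problem studied by Yu \cite{Yu24}, which asks for the maximum of $\E\Phi(T_\rho f)$ over Boolean functions of a given mean. It corresponds to $\Phi(t)=t^2$ at correlation $\sqrt\rho$. The dictator conjectures in \cite{Yu24} concern mean $\frac12$. This paper treats small means, where the shape of the optimal set depends on the noise.

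\subsection{Related Questions}

There are two classical candidates. A \emph{subcube} of codimension $k$, that is, an intersection of $k$ dictator sets, has measure $2^{-k}$ and $S_p=(1-p)^k$. By a \emph{Hamming ball} we mean a set lying between two concentric balls of consecutive radii. As $n\to\infty$, the noise stability of a Hamming ball of measure $\alpha$ tends to
\[
\Lambda_\rho(\alpha):=\Psi_\rho\big(\Psi^{-1}(\alpha),\Psi^{-1}(\alpha)\big).
\]
Here $\Psi$ is the standard Gaussian distribution function, and $\Psi_\rho$ is its bivariate version with correlation $\rho$. For fixed $k$ and $p\to0$, subcubes are the better of the two. For fixed $p\in(0,\frac12)$ and $k\to\infty$, balls are better.

\begin{question}\label{q}
How large is $\mathbf S_\rho(\alpha)$? Can a third family beat both candidates? For which $k$ and $p$ are subcubes exactly optimal?
\end{question}

These questions are a main theme of the monograph \cite{YT22}. They also govern the extraction of common randomness, in which two parties holding $\X$ and $\Y$ try to agree on $k$ random bits without communicating \cite{BM11}. The same competition arises for mutual information. Courtade and Kumar \cite{CK14} proposed that subcubes are the most informative sets of their size, and balls refute this at small measure; see \cite{KOW15}.

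\subsection{Related Works}

For balanced functions much is now known. Yu \cite{Yu24} proved that dictators are locally optimal, and deduced the balanced Courtade--Kumar conjecture for $\rho\le0.914$. The full conjecture was then proved in \cite{CGJ26,KT26,MB26}, the Li--M\'edard conjecture in \cite{Yu26}, and the symmetric $q$-stability conjecture in \cite{JMW26}. These results do not identify the optimal sets of a prescribed small measure.

For Question \ref{q}, subcubes are optimal for every $\rho$ when $\alpha=\frac12$ \cite{Wit75} or $\alpha=\frac14$ \cite{YT21}. When $n$ is fixed and $p\to0$, their optimality follows from the edge-isoperimetric inequality \cite{Har64}, in a range of $p$ that depends on $n$. The standard dimension-free bound is the small-set expansion theorem \cite{KKL88,OD14},
\begin{equation}\label{eq:sse}
S_p(A)\le\mu(A)^{p/(1-p)} .
\end{equation}
For fixed $p$ it has the correct exponent as $\mu(A)\to0$. When $p\ln(1/\mu(A))$ is of constant order, it is not matched by either candidate. Exponents for sets of exponentially small measure are studied in \cite{OPS20,KS21,YT22}. The limit $\rho\to0$ leads to the level-one Fourier weight, which at small measure is maximized by Hamming balls as $n\to\infty$ \cite{Yu25}.

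\subsection{Our Contributions}

Our first result says that for small sets no third family does asymptotically better, at any noise level.

\begin{theorem}\label{thm:A}
As $\alpha\to0$, uniformly in $\rho\in[0,1]$,
\[
\mathbf S_\rho(\alpha)=(1+o(1))\max\Big\{\alpha\Big(\frac{1+\rho}2\Big)^{\log_2(1/\alpha)},\ \Lambda_\rho(\alpha)\Big\}.
\]
In particular, if $p\log_2(1/\alpha)\to\lambda<\infty$, then $\mathbf S_\rho(\alpha)/\alpha\to\max\{e^{-\lambda},\erfc\sqrt{\lambda\ln2}\}$.
\end{theorem}

Let $\lambda_*\approx3.94$ be the unique positive root of $e^{-\lambda}=\erfc\sqrt{\lambda\ln2}$. Our second result removes the error term throughout the subcube phase.

\begin{theorem}\label{thm:B}
For every positive $\lambda\ne\lambda_*$ there is $p_0>0$ such that the following holds for $0<p\le p_0$.
\begin{enumerate}
\item Let $\lambda<\lambda_*$. For every $n$ and every $A\subseteq\{\pm1\}^n$ whose measure $\alpha$ satisfies $p\log_2(1/\alpha)\le\lambda$,
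\begin{equation}\label{eq:main}
S_p(A)\le(1-p)^{\log_2(1/\alpha)},
\end{equation}
with equality if and only if $A$ is a subcube.
\item Let $\lambda>\lambda_*$. For every dyadic $\alpha$ with $p\log_2(1/\alpha)\ge\lambda$, Hamming balls of measure $\alpha$ in large dimension violate \eqref{eq:main}.
\end{enumerate}
\end{theorem}

Thus $\mathbf S_\rho(2^{-k})=(\frac{1+\rho}4)^k$ holds for $k$ up to $(\lambda_*+o(1))/p$, and no further. The derivative of \eqref{eq:main} at $p=0$ is the edge-isoperimetric inequality.

The idea is as follows. After a suitable random restriction, the uniform measure on $A$ looks like a product measure on the coordinates hit by the noise. For product measures, a Fourier representation shows that the relevant overlap is at most a log-convex function of the empirical distribution of the biases. Equal biases are therefore extremal. A calculation with Bessel functions then shows that the best common bias is either $1$ (subcubes) or tends to $0$ (balls).

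Several ingredients have precedents. The entropy form of Chang's lemma is from \cite{IMR14}. Martingales obtained by gradually revealing the input are used in \cite{Eld15,EWW23}, and the reduction of correlations by conditioning on random coordinates appears in \cite{Mon08,RT12}. As in \cite{Yu24}, the exact result combines a local optimality statement with a global bound.

\subsection{Organization}

Section 2 sets up random restrictions, and Section 3 gives the comparison with product measures. Theorems \ref{thm:A} and \ref{thm:B} are proved in Sections 4 and 5. Section 6 treats common randomness and states what remains open. Three lemmas are proved in Appendices A--C.

\section{Preliminaries}

The case $p=0$ is trivial, so let $0<p\le\frac12$. Put
\[
\kappa:=\frac1{\ln2},\qquad s:=\frac p{1-p},\qquad\gamma:=-\log_2(1-p)=\log_2(1+s).
\]
No constant or error term below depends on $n$ or on the set. The letter $\sigma$ denotes a uniform sign, and $D(\cdot\|\cdot)$ denotes relative entropy. Define
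\[
\varphi(z):=\E[(1+\sigma z)\ln(1+\sigma z)]=\sum_{j\ge1}\frac{z^{2j}}{2j(2j-1)},\qquad|z|\le1 .
\]
Thus $\frac{z^2}2+\frac{z^4}{12}\le\varphi(z)\le\min\{z^2\ln2,\ \frac{z^2}2+z^4\}$.

From here through Section 5, and in the appendices, $\X$ is uniform \emph{on $A$}, with law $\nu$. Let $N$ be the set of flipped coordinates, and let $\mathbf x^N$ be $\mathbf x$ with these coordinates flipped. Let $z_i:=\E X_i$, and let $P$ be the product measure with the same means as $\nu$. Subscripts on measures denote marginals. Define
\[
L:=\ln\frac1{\mu(A)},\qquad\TC:=D(\nu\|P)=L-\sum_i\varphi(z_i)\ge0,
\]
and
\[
Z:=pL,\qquad\Delta:=p\,\TC,\qquad\Xi:=\E_N D(\nu_N\|P_N),\qquad Q:=e^{-\gamma L}.
\]
The quantity $\TC$ is the total correlation of $\nu$, and $Q$ is the right side of \eqref{eq:main}.

For $J\subseteq[n]$, let $A_J:=\{\mathbf y\in\{\pm1\}^{J^c}:(\X_J,\mathbf y)\in A\}$ be the section of $A$ through $\X$. Given $\X_J$, the remaining coordinates are uniform on $A_J$.

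\begin{lemma}\label{lem:tc}
Let $J$ contain each coordinate independently with probability $x$. Put $H(x):=\E D(\nu_J\|\mu_J)$ and $G(x):=\E\,\TC(A_J)$. Then $H(x)\le xL$, the function $G$ is nonincreasing, and
\[
\Xi\le p\,(G(0)-G(p))\le\Delta .
\]
\end{lemma}

\begin{proof}
By the chain rule for entropy, $H'(x)=\sum_i\E\,\varphi\big(\E[X_i\mid\X_{J\setminus\{i\}}]\big)$. This is nondecreasing in $x$ by Jensen's inequality. So $H$ is convex, with $H(0)=0$ and $H(1)=L$. Moreover $G=L-H-(1-x)H'$, whence $G'=-(1-x)H''\le0$. Finally,
\[
\Xi=H(p)-pH'(0)=\int_0^p(p-x)H''(x)\dd x\le p\int_0^p(1-x)H''(x)\dd x .\qedhere
\]
\end{proof}

Now reveal the coordinates of $\X$ at independent exponential times of rate one. For $0\le t\le T:=\ln\frac1{2p}$, let $A_t$ be the section determined by the coordinates revealed by time $t$, and let $p_t:=pe^t$. A subscript $t$ means that a quantity is evaluated at the pair $(A_t,p_t)$. In particular $S_t:=S_{p_t}(A_t)$.

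We can generate $\Y$ by resampling uniformly the coordinates that are still hidden at time $T$. Then $S_t$ is the conditional probability of $\{\Y\in A\}$ at time $t$. Hence
\begin{equation}\label{eq:mart}
S_t\text{ is a martingale},\qquad S_0=S_p(A),\qquad S_T=e^{-L_T}.
\end{equation}
By Lemma \ref{lem:tc}, $\TC_t$ is a supermartingale. A hidden coordinate with current mean $z_i$ takes the value $\pm1$ with probability $\frac{1\pm z_i}2$, and revealing it decreases $L$ by $\ln(1\pm z_i)$. So the drift of a smooth function $V(t,L_t)$ is
\begin{equation}\label{eq:gen}
\mathcal LV=\partial_tV+\sum_i\Big(\E\big[(1+\sigma z_i)\,V(t,L-\ln(1+\sigma z_i))\big]-V(t,L)\Big),
\end{equation}
where terms with $1+\sigma z_i=0$ are zero.

Let $\varphi_a(z):=(1-a)\varphi(z)+az^2/2$ for $0\le a\le1$, and $\varphi_a(z):=z^2/2$ for $1\le a\le2$. Then $\varphi_a$ is nonincreasing in $a$, and
\begin{equation}\label{eq:twopt}
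\E(1+\sigma z)^{1+a}-1\le a(1+a)\varphi_a(z),\qquad0\le a\le2 .
\end{equation}
To see this, compare second derivatives in $z$. For $a\le1$ use $w^{a-1}\le(1-a)w^{-1}+a$, and for $a\ge1$ use Jensen's inequality.

\begin{lemma}\label{lem:super}
Let $\theta\ge1$ and $a_t:=\theta p_t/(1-\theta p_t)$. As long as $\theta p_t\le\frac23$, the process
\[
e^{-a_tL_t}+\int_0^ta_u(1+a_u)e^{-a_uL_u}\,\TC_u\dd u
\]
is a supermartingale.
\end{lemma}

\begin{proof}
Combine \eqref{eq:gen} and \eqref{eq:twopt} with $\varphi_a\le\varphi$ and $\frac{\mathrm d}{\mathrm dt}a_t=a_t(1+a_t)$.
\end{proof}

The choice $\theta=1$, $t=T$ recovers \eqref{eq:sse}.

We also need the asymptotics of $\Lambda_\rho$. For $r=\Psi^{-1}(1-\alpha)>0$, Owen's formula \cite{Owe56} reads
\[
\Lambda_\rho(\alpha)=\frac1\pi\int_{\sqrt s}^\infty\frac{e^{-r^2(1+x^2)/2}}{1+x^2}\dd x .
\]
As $\alpha=e^{-L}\to0$, we have $r^2\sim2L$ and $e^{-r^2/2}\sim\alpha\sqrt{4\pi L}$. Hence $\Lambda_\rho(\alpha)/\alpha\sim\erfc(r\sqrt{s/2})/(1+s)$, uniformly in $s\in[0,1]$. Consequently,
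\begin{align}
\Lambda_\rho(\alpha)/\alpha&\to\erfc\sqrt x&&\text{if }pL\to x<\infty,\label{eq:ball1}\\
\Lambda_\rho(\alpha)/\alpha&\sim V(s,L):=\frac{2e^{-sL}(4\pi L)^{(s-1)/2}}{(1+s)\sqrt s}&&\text{if }pL\to\infty.\label{eq:ball2}
\end{align}

\section{Comparison with Product Measures}

Let $\xi$ be a standard Cauchy variable. For $0<|z|<1$ and $x\ge0$, define
\[
F_z(x):=\E\exp\Big(-x\,\frac{1-\sqrt{1-z^2}\,\cos(\xi\artanh z)}{\varphi(z)}\Big).
\]
This is even in $z$, and it extends continuously to $[-1,1]$ by
\[
F_0(x)=\E e^{-x(1+\xi^2)}=\erfc\sqrt x,\qquad F_{\pm1}(x)=e^{-\kappa x}.
\]
Put $F:=\max\{F_0,F_1\}$. The function $\ln F_0(x)+\kappa x$ is strictly convex, starts from $0$ with slope $-\infty$, and tends to $\infty$. So it has a unique positive zero $Z_*=\lambda_*\ln2$. We have $F_0<F_1$ on $(0,Z_*)$ and $F_0>F_1$ on $(Z_*,\infty)$.

\begin{proposition}[Product Bound]\label{prop:prod}
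For every positive $x\ge Z-\Delta$,
\[
S_p(A)\le\prod_iF_{z_i}(x)^{p\varphi(z_i)/x}+\sqrt{2\Delta}.
\]
\end{proposition}

\begin{proof}
Since $\nu$ is uniform on $A$,
\begin{equation}\label{eq:overlap}
\P(\Y\in A\mid N)=\sum_{\mathbf x}\min\{\nu(\mathbf x),\nu(\mathbf x^N)\}\le\sum_{\mathbf y\in\{\pm1\}^N}\min\{\nu_N(\mathbf y),\nu_N(-\mathbf y)\}.
\end{equation}
Replacing $\nu_N$ by $P_N$ decreases the last sum by at most $\|\nu_N-P_N\|_1$. By Pinsker's inequality and Lemma \ref{lem:tc}, the mean of this error is at most $\sqrt{2\Xi}\le\sqrt{2\Delta}$.

The identity $\E e^{\mathrm i\xi w}=e^{-|w|}$ gives $\min\{a,b\}=\E[a^{(1+\mathrm i\xi)/2}b^{(1-\mathrm i\xi)/2}]$ for $a,b\ge0$. The sum for $P_N$ now factorizes:
\[
\E_N\sum_{\mathbf y}\min\{P_N(\mathbf y),P_N(-\mathbf y)\}=\E_\xi\prod_i\Big(1-p\big(1-\sqrt{1-z_i^2}\,\cos(\xi\artanh z_i)\big)\Big).
\]
A coordinate with $|z_i|=1$ contributes the factor $1-p$. All factors are nonnegative, since $p\le\frac12$. Apply $1-w\le e^{-w}$ to each factor. Then apply H\"older's inequality with the weights $p\varphi(z_i)/x$, whose sum is $(Z-\Delta)/x\le1$.
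\end{proof}

The next lemma explains why there are exactly two phases. It is proved in Appendix A.

\begin{lemma}\label{lem:ends}
For $x>0$ and $0<|z|<1$, we have $F_z(x)<F(x)$.
\end{lemma}

Taking $x=Z-\Delta$ gives the following bound, which is trivial when $Z=\Delta$.

\begin{corollary}\label{cor:prod}
For every nonempty $A$, we have $S_p(A)\le F(Z-\Delta)+\sqrt{2\Delta}$.
\end{corollary}

\section{Asymptotic Optimality of Subcubes and Hamming Balls}

\subsection{Noise Stability with Bounded $Z$}

The quantity $\Delta$ need not be small for $A$ itself, but it is small for the sections that matter.

\begin{proposition}\label{prop:window}
As $p\to0$, uniformly over all nonempty sets, $S_p(A)\le F(Z)+o(1)$.
\end{proposition}

\begin{proof}
By \eqref{eq:sse} we may assume that $Z$ is bounded. Fix $\epsilon>0$. Lemma \ref{lem:super} with $\theta=1$ gives $\int_0^T\E[e^{-s_tL_t}\Delta_t]\dd t\le1$. So there is a time $t\le\frac12\ln\frac1p$ with $\E[e^{-s_tL_t}\Delta_t]\le2/\ln\frac1p$. Since $S_t\le e^{-s_tL_t}$ by \eqref{eq:sse}, it follows that $\E[S_t;\Delta_t>\epsilon]=o(1)$.

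At this time $p_t\le\sqrt p$. If $Z>\epsilon$, Lemma \ref{lem:super} with $\theta=p^{-1/4}$ and Markov's inequality give
\[
\P(Z_t<Z-\epsilon)\le\exp\Big(\frac{\theta(Z-\epsilon)}{1-p^{1/4}}-\theta Z\Big)=o(1).
\]
If $Z\le\epsilon$, this probability is zero. Outside the two exceptional events, Corollary \ref{cor:prod} gives $S_t\le F([Z-2\epsilon]^+)+\sqrt{2\epsilon}$. Use $S_p(A)=\E S_t$ and let $\epsilon\to0$.
\end{proof}

\subsection{Noise Stability with $Z\to\infty$}

Here an additive error is of no use. Instead we show that $V(s_t,L_t)$ is almost a supermartingale. This needs a second-order form of Chang's lemma, proved in Appendix B. For $s\in(0,1]$ and $L>0$, put
\[
\mathcal E_s(A):=\sum_i\varphi_s(z_i)-L+\tfrac12\ln(4\pi L)-1 .
\]

\begin{lemma}\label{lem:chang}
There is an absolute constant $C$ such that $\mathcal E_s(A)\le C+\frac12\ln\frac1s$. For fixed $s$, we have $\mathcal E_s(A)\le o(1)$ as $L\to\infty$.
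\end{lemma}

\begin{proposition}\label{prop:large}
As $Z\to\infty$, uniformly in $p\in(0,\frac12]$, we have $S_p(A)\le(1+o(1))V(s,L)$.
\end{proposition}

\begin{proof}
Fix $M\ge2$ and let $\tau:=\inf\{t:s_tL_t<M\}$. We compute the drift of $V(s_t,L_t)$ before $\tau$, dropping the subscript $t$. The time derivative contributes
\[
s(1+s)\,\partial_s\ln V=s(1+s)\big(\tfrac12\ln(4\pi L)-L\big)-s-\tfrac{1+s}2
\]
to $\mathcal LV/V$. Put $a:=s+\frac{1-s}{2L}\in[s,1]$. For $y\le\ln2$, Taylor's theorem gives
\[
\frac{V(s,L-y)}{V(s,L)}=e^{sy}\Big(1-\frac yL\Big)^{-(1-s)/2}\le e^{ay}+\frac{Cy^2}{L^2}.
\]
Also $\E[(1+\sigma z)\ln^2(1+\sigma z)]\le C\varphi(z)$ and $\sum_i\varphi(z_i)\le L$. By \eqref{eq:twopt}, the jumps therefore contribute at most
\[
a(1+a)\sum_i\varphi_s(z_i)+\frac CL\le s(1+s)\sum_i\varphi_s(z_i)+\frac{(1+2s)(1-s)}2+\frac{C'}L .
\]
Adding the two contributions and using $L\ge M/s$, we obtain
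\[
\mathcal LV\le s(1+s)\big(\eta_M(s)+C'/M\big)V,\qquad\eta_M(s):=\sup\{[\mathcal E_s(B)]^+:L(B)\ge M/s\}.
\]
Since $\mathrm ds=s(1+s)\dd t$ and $V(1,L)=e^{-L}$, \eqref{eq:mart} yields
\[
S_p(A)\le V(s_0,L_0)\exp\Big(\int_0^1\eta_M(s)\dd s+\frac{C'}M\Big)+\P(\tau\le T).
\]

For $\theta=\frac43$, the exponent in Lemma \ref{lem:super} satisfies $\frac43s_t\le a_t\le2s_t$ on $[0,T]$. Hence $\P(\tau\le T)\le e^{2M-4s_0L_0/3}$. This is $o(V(s_0,L_0))$, because $V(s,L)\ge e^{-sL}/\sqrt{4\pi sL}$ for $L\ge1$. Finally, $\int_0^1\eta_M\to0$ as $M\to\infty$, by Lemma \ref{lem:chang} and dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A} and of Theorem \ref{thm:B}(2)]
It suffices to consider sequences with $\alpha\to0$ and $Z\to x\in[0,\infty]$. Hamming balls always give $\mathbf S_\rho(\alpha)\ge\Lambda_\rho(\alpha)$.

Suppose $x<\infty$. Then $p\to0$, $Q\to F_1(x)$, and $\Lambda_\rho(\alpha)/\alpha\to F_0(x)$ by \eqref{eq:ball1}. Proposition \ref{prop:window} gives the upper bound. For the remaining lower bound, write $\alpha=\sum_{j\in E}2^{-j}$ and take a union of disjoint subcubes of codimensions $j\in E$. By Jensen's inequality,
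\[
S_p\ge\sum_{j\in E}\frac{2^{-j}}\alpha(1-p)^j\ge(1-p)^{\log_2(1/\alpha)+O(1)}\to F_1(x).
\]

Suppose $x=\infty$. Proposition \ref{prop:large} and \eqref{eq:ball2} give the upper bound. We have $\gamma-s\ge cs(1-s)$ for an absolute $c>0$, by strict concavity of $\log_2(1+s)$. Therefore
\[
Q/V(s,L)\le\exp\big(-(1-s)\big(csL-\tfrac12\ln(4\pi sL)\big)\big)\le1
\]
for large $Z$. So the maximum in Theorem \ref{thm:A} is asymptotic to $\Lambda_\rho(\alpha)$.

If $p\to0$ and $x>Z_*$, the same estimates give $\limsup\alpha Q/\Lambda_\rho(\alpha)<1$. This proves Theorem \ref{thm:B}(2).
\end{proof}

\section{Exact Optimality of Subcubes}

Doubling the measure changes $Q$ only by a factor $1+O(p)$. So an exact result needs much more precision than Proposition \ref{prop:window} provides. We first treat sets close to a subcube, and then show that any competitor must be close to one.

\subsection{Local Optimality}

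\begin{proposition}[Local Optimality of Subcubes]\label{prop:local}
Let $p$ be sufficiently small, let $\mathcal C$ be a subcube of codimension $k$, and let $A\neq\mathcal C$ satisfy $\mu(A\triangle\mathcal C)\le\mu(\mathcal C)/16$. Suppose that $A\setminus\mathcal C$ is empty or that $S_p(A\setminus\mathcal C)\le(1-p)^{k+2}$. Then $S_p(A)<Q$.
\end{proposition}

\begin{proof}
Let $B_1=\mathcal C\setminus A$ and $B_2=A\setminus\mathcal C$ have measures $\epsilon_12^{-k}$ and $\epsilon_22^{-k}$. The function $T_\rho1_{\mathcal C}$ equals $(1-p)^k$ on $\mathcal C$, and it is at most $s(1-p)^k$ elsewhere. Expand the stability of $1_A=1_{\mathcal C}-1_{B_1}+1_{B_2}$. Drop the nonpositive term involving both $B_1$ and $B_2$, and apply \eqref{eq:sse} to $B_1$ inside $\mathcal C$. This gives
\[
\frac{\mu(A)S_p(A)}{2^{-k}(1-p)^k}\le1-(2-\epsilon_1^s)\epsilon_1+\big((1-p)^2+2s\big)\epsilon_2 .
\]
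Since $\gamma=\kappa p+O(p^2)$ and $\kappa<\ln16$, for small $p$ we have $2-\epsilon_1^s>1+\gamma>(1-p)^2+2s$. So the right side is strictly less than
\[
1+(1+\gamma)(\epsilon_2-\epsilon_1)\le(1+\epsilon_2-\epsilon_1)^{1+\gamma}=\frac{\mu(A)\,Q}{2^{-k}(1-p)^k}.\qedhere
\]
\end{proof}

The set $A\setminus\mathcal C$ may be far too small to lie in the subcube phase. The following observation deals with this.

\begin{lemma}\label{lem:enlarge}
If $0<\mu(B)\le\delta\le\frac12$, there is a set $B'$ in some cube with $\delta\le\mu(B')\le2\delta$ and $S_p(B')\ge S_p(B)$.
\end{lemma}

\begin{proof}
Take $m$ disjoint blocks of coordinates, and let $B'$ be the event that some block lies in $B$. Choose the least $m$ for which $\mu(B')\ge\delta$. Given $\X\in B'$, the first block of $\X$ that lies in $B$ is uniform on $B$. It stays in $B$ with probability $S_p(B)$.
\end{proof}

\subsection{Global Optimality}

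We need a measure of how far the biases are from those of a subcube. Let $\beta_i:=(1-|z_i|)/2$. Then $h_i:=\ln2-\varphi(z_i)$ is the binary entropy of $\beta_i$, so $h_i\ge\beta_i\ln(1/\beta_i)$. Put $c_0:=e^{-2Z_*}$, so that $Q\ge c_0$ whenever $Z\le Z_*$, and put $\beta_0:=e^{-4/c_0}$.

Call a coordinate \emph{frozen} if $\beta_i\le\beta_0$, and let $K$ be the set of frozen coordinates. For $i\in K$ we have $2\beta_i\le c_0h_i/2$ and $h_i\le\varphi(z_i)$. Define
\[
R':=p\sum_{i\notin K}\varphi(z_i),\qquad R'':=p\sum_{i\in K}h_i,\qquad R:=R'+R''.
\]
Then $R\le Z$, $|K|=O(L)$, and
\begin{equation}\label{eq:K}
p\,(L-|K|\ln2)=\Delta+R'-R''.
\end{equation}
The next lemma refines Corollary \ref{cor:prod} to a bound with linear error terms. It is proved in Appendix C.

\begin{lemma}\label{lem:linear}
For $Z_2\in(0,Z_*)$ there are $c\in(0,\frac14)$ and $C<\infty$ such that, for all sufficiently small $p$ and all sets with $Z\le Z_2$,
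\[
S_p(A)\le Q\big(1+(\kappa-c)\Delta-cR+C\Xi\big).
\]
\end{lemma}

It matters that the coefficient of $\Delta$ is smaller than $\kappa$, because $Q_t$ decreases at relative rate about $\kappa\Delta_t$.

\begin{proposition}\label{prop:global}
Fix $Z_1\in(0,Z_*)$. As $p\to0$, every set with $Z\le Z_1$ and $S_p(A)\ge Q$ has the following properties.
\begin{enumerate}
\item $S_p(A)\le Q+O(p^5)$.
\item There is a subcube $\mathcal C$ with $\mu(A\triangle\mathcal C)=o(\mu(\mathcal C))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $c,C$ from Lemma \ref{lem:linear} with $Z_2=(Z_1+Z_*)/2$. Fix a large $t_0\ge1$ and a small $\epsilon\in(0,(Z_2-Z_1)/2)$ such that $e^{\kappa\epsilon}<1+2\epsilon<\frac32$ and
\begin{equation}\label{eq:choice}
\frac{(1+2\epsilon)(\kappa-c)}{1-e^{-t_0}}\le(1-3\epsilon)\kappa-\frac c2 .
\end{equation}
We only use times $t\le t_0+2$, so $p\le p_t=O(p)$. Let $\tau:=\inf\{t:|Z_t-Z|>\epsilon\}$. For $t<\tau$ and small $p$, we have $Z_t\le Z_2$ and $|Q_t/Q-1|\le2\epsilon$. Write $\bar\Delta(t):=\E[\Delta_t;t<\tau]$, define $\bar R(t)$ and $\bar\Xi(t)$ in the same way, and put $\mathcal D(t):=\int_0^t\bar\Delta$. Let $\omega(w):=e^w-1-w$.

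\emph{Step 1: the stopping time.} By \eqref{eq:gen}, $M_t:=Z_t-Z-\int_0^t\Delta_u\dd u$ is a martingale. For $\theta=\pm p^{-1/2}$, the relative drift of $e^{\theta M_t}$ before $\tau$ is
\[
\sum_i\E\big[(1+\sigma z_i)\,\omega\big(-\theta p_t\ln(1+\sigma z_i)\big)\big]=O\Big(\theta^2p^2\sum_iz_i^2\Big)=O(1).
\]
By the maximal inequality, outside an event of probability $O(e^{-\epsilon/(2\sqrt p)})$ we have $|M_{t\wedge\tau}|<\epsilon/2$ at all times considered. In that case $\tau\le t$ forces $\int_0^\tau\Delta_u\dd u\ge\epsilon/2$. Moreover the jump at $\tau$ is smaller than $\epsilon$, so $Z_\tau\le Z_2$, and Proposition \ref{prop:window} gives $S_\tau\le Q_\tau+o(1)$. By Markov's inequality,
\begin{equation}\label{eq:stop}
\E[S_\tau-Q_\tau;\ \tau\le t]\le o(1)\mathcal D(t)+O(p^5).
\end{equation}

\emph{Step 2: the drift of $Q_t$.} We have $\frac{\mathrm d}{\mathrm dt}\gamma_t=\kappa s_t$ and $s_t=\gamma_t\ln2+\omega(\gamma_t\ln2)$. Hence \eqref{eq:gen} gives $\mathcal LQ_t/Q_t=-\kappa s_t\TC_t+\sum_ie_i$, where
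\[
e_i:=\E\big[(1+\sigma z_i)\,\omega\big(\gamma_t\ln(1+\sigma z_i)\big)\big]-\kappa\varphi(z_i)\,\omega(\gamma_t\ln2).
\]
For $i\notin K$ we use $e_i\le O(p^2)\varphi(z_i)$. For $i\in K$, the expectation is at most $\omega(\gamma_t\ln2)+\frac12\gamma_t^2\beta_i\ln^2(2\beta_i)$, while $\kappa\varphi(z_i)=1-\kappa h_i$. Separating the cases $\beta_i\ge p^5$ and $\beta_i<p^5$, we get $e_i\le O(p^2)(h_i\ln\frac1p+p^4)$. Since $|K|=O(1/p)$ before $\tau$,
\begin{equation}\label{eq:driftQ}
\mathcal LQ_t\le Q_t\big(-\kappa\Delta_t+o(1)R_t+O(p^5)\big),\qquad t<\tau .
\end{equation}

\emph{Step 3: absorbing the errors.} By \eqref{eq:mart}, $S_p(A)=\E S_{t\wedge\tau}$. Lemma \ref{lem:linear}, \eqref{eq:stop} and \eqref{eq:driftQ} now give, for $t\le t_0+1$,
\begin{equation}\label{eq:master}
\begin{split}
0\le\frac{S_p(A)}Q-1\le{}&-(1-3\epsilon)\kappa\mathcal D(t)+(1+2\epsilon)(\kappa-c)\bar\Delta(t)\\
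&-\frac c2\bar R(t)+2C\,\bar\Xi(t)+o(1)\int_0^t\bar R+O(p^5).
\end{split}
\end{equation}
Since $\TC_t$ is a nonnegative supermartingale, $e^{-t}\bar\Delta(t)$ is nonincreasing. Therefore
\begin{equation}\label{eq:growth}
\mathcal D(t)\ge(1-e^{-t})\bar\Delta(t),\qquad\mathcal D(t_0+1)=O(\mathcal D(t_0)).
\end{equation}
Integrating \eqref{eq:master} over $[0,t_0+1]$ and using $\bar\Xi\le\bar\Delta$, we find
\[
\int_0^{t_0+1}\bar R=O\big(\mathcal D(t_0)+p^5\big).
\]
Next choose $d=O(p)$ with $1-e^{-d}\ge p_{t_0+1}$. Lemma \ref{lem:tc}, applied to $A_t$, gives $\bar\Xi(t)\le\bar\Delta(t)-e^{-d}\bar\Delta(t+d)$. After multiplication by $e^{-t}$ the right side telescopes, so
\[
\int_{t_0}^{t_0+1}\bar\Xi\le e\,d\,\bar\Delta(t_0)=O(p)\,\mathcal D(t_0).
\]
For $t\ge t_0$, the first two terms on the right of \eqref{eq:master} sum to at most $-\frac c2\mathcal D(t_0)$, by \eqref{eq:choice} and \eqref{eq:growth}. Integrating \eqref{eq:master} over $[t_0,t_0+1]$ thus gives $\frac c2\mathcal D(t_0)\le o(1)\mathcal D(t_0)+O(p^5)$. We conclude that
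\begin{equation}\label{eq:tiny}
\int_0^1(\bar\Delta+\bar R)=O(p^5),\qquad\P(\tau\le1)=O(p^5),
\end{equation}
the second bound by Step 1. Integrating \eqref{eq:master} over $[0,1]$ proves Statement 1.

\emph{Step 4: finding the subcube.} For small $t$, define $t'$ by $1-e^{-t'}=2(1-e^{-t})$. By \eqref{eq:tiny}, we can choose $t\in[p^2,2p^2]$ such that $\bar\Delta+\bar R=O(p^3)$ at both $t$ and $t'$. Form disjoint random sets $I,I'$ by placing each coordinate independently in $I$ with probability $1-e^{-t}$, in $I'$ with the same probability, and otherwise in neither. Then $A_I$ and $A_{I'}$ are distributed as $A_t$, and $A_{I\cup I'}$ as $A_{t'}$.

For $J\in\{I,I',I\cup I'\}$, let $\mathcal C_J\subseteq\{\pm1\}^n$ be the subcube that fixes each frozen coordinate of $A_J$ to its likelier value. By Markov's inequality and \eqref{eq:K}, with probability $1-o(1)$,
\[
L(A_J)=\operatorname{codim}(\mathcal C_J)\ln2+o(1),\qquad\P(\X\notin\mathcal C_J\mid J,\X_J)=o(1).
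\]
By Lemma \ref{lem:tc}, $\E D(\nu_J\|\mu_J)=O(p^2L)=O(p)$. So for most $(I,I')$ the law of $\X_J$ is $o(1)$-close to uniform in total variation. Its density at $\X_J$ is $e^{L-L(A_J)}$, so $L(A_J)=L+o(1)$ with probability $1-o(1)$. Hence, with probability $1-o(1)$, all three subcubes have the same codimension $k$, a nonrandom integer with $\mu(A)=(1+o(1))2^{-k}$.

Since $k=O(1/p)$, with probability $1-o(1)$ the set $I'$ avoids the frozen coordinates of $A_I$. By Markov's inequality, with probability $1-o(1)$ we also have $\P(\X\notin\mathcal C_I\mid I,I',\X_{I\cup I'})\le\beta_0$. These coordinates then stay frozen in $A_{I\cup I'}$, with the same likelier values. Comparing codimensions gives $\mathcal C_I=\mathcal C_{I\cup I'}$. By symmetry,
\[
\P\big(\X\in\mathcal C_I=\mathcal C_{I'},\ \operatorname{codim}\mathcal C_I=k\big)=1-o(1).
\]
Fix a pair $(I,I')$ for which this holds conditionally and $\X_{I\cup I'}$ is $o(1)$-close to uniform. Under the uniform law, $\mathcal C_I$ and $\mathcal C_{I'}$ are independent, and they agree with probability $1-o(1)$. So $\mathcal C_I$ takes a single value $\mathcal C$ with probability $1-o(1)$. Then $\P(\X\in\mathcal C)=1-o(1)$ and $\mu(\mathcal C)=2^{-k}=(1+o(1))\mu(A)$. This proves Statement 2.
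\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(1)]
Subcubes give equality. Fix $Z_1\in(\lambda\ln2,Z_*)$, and suppose that $Z\le\lambda\ln2$ and $S_p(A)\ge Q$. For small $p$, Proposition \ref{prop:global}(2) gives a subcube $\mathcal C$, of codimension $k$ say, with $\mu(A\triangle\mathcal C)\le2^{-k-4}$.

If $B=A\setminus\mathcal C$ is nonempty, apply Lemma \ref{lem:enlarge} with $\delta=2^{-k-4}$. The resulting set $B'$ satisfies $pL(B')\le Z_1$ for small $p$. By Proposition \ref{prop:global}(1),
\[
S_p(B)\le S_p(B')\le(1-p)^{k+3}+O(p^5)\le(1-p)^{k+2},
\]
since $(1-p)^k$ is bounded away from zero. Proposition \ref{prop:local} now forces $A=\mathcal C$.
\end{proof}

\section{Extensions}

In this section $\X$ is again uniform on the whole cube. Since $T_\rho$ is positive semidefinite,
\begin{equation}\label{eq:cs}
\P(\X\in A,\Y\in B)\le\sqrt{\mu(A)S_p(A)\,\mu(B)S_p(B)} .
\end{equation}
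So the bounds in Theorems \ref{thm:A} and \ref{thm:B} also hold for two different sets of the same measure.

Now let $f$ and $g$ map $\{\pm1\}^n$ to a finite set, each taking every value with probability at most $2^{-k}$. Outputting the first $k$ bits gives $\P(f(\X)=g(\Y))=(1-p)^k$. Bogdanov and Mossel \cite{BM11} proved the upper bound $2^{-kp/(1-p)}$, and showed that the first $k$ bits are suboptimal when $kp$ is large. In the following range they are exactly optimal.

\begin{corollary}
Let $0<\lambda<\lambda_*$. If $p$ is sufficiently small and $1\le k\le\lambda/p$, then all such $f$ and $g$ satisfy $\P(f(\X)=g(\Y))\le(1-p)^k$.
\end{corollary}

\begin{proof}
Every nonempty fibre $B$ of $f$ or $g$ satisfies $S_p(B)\le(1-p)^k$. If $\mu(B)\ge2^{-k-1}$, this follows from Theorem \ref{thm:B} with a slightly larger $\lambda$. Lemma \ref{lem:enlarge} reduces the other case to this one. Now sum \eqref{eq:cs} over corresponding fibres and apply the Cauchy--Schwarz inequality.
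\end{proof}

Our results have two limitations. The constant $p_0$ has not been computed, and above the transition we prove the optimality of Hamming balls only up to a factor $1+o(1)$. It is natural to ask whether $\mathbf S_\rho(2^{-k})=\max\{(\frac{1+\rho}4)^k,\Lambda_\rho(2^{-k})\}$ holds exactly, for all $\rho$ at once, when $k$ is large. The corresponding transition for other convex functions $\Phi$ is not determined here.

\appendix

\section{Proof of Lemma \ref{lem:ends}}

Write $z=\tanh b$ with $b>0$, and put
\[
\ell:=\ln\cosh b,\qquad\varepsilon:=e^{-\ell}=\sqrt{1-z^2},\qquad\varphi:=\varphi(z)=bz-\ell,\qquad y:=\varepsilon\ell/\varphi .
\]
The derivatives of $\ell$, $\varepsilon$ and $\varphi$ in $b$ are $z$, $-\varepsilon z$ and $b\varepsilon^2$. Let $I_0,I_1$ be the modified Bessel functions and let $\mathcal J:=I_1/I_0$. The function $\mathcal J$ increases from $0$ to $1$ on $(0,\infty)$, and it satisfies $\mathcal J'(u)=1-\mathcal J(u)/u-\mathcal J(u)^2>0$.

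\emph{The derivative in $b$.} The law of $b\xi$ modulo $2\pi$ is the Poisson kernel, with density $\frac1{2\pi}\frac z{1-\varepsilon\cos\vartheta}$. Hence $F_z(x)=G(x/\varphi,\varepsilon)$, where
\[
G(m,\varepsilon):=\frac1\pi\int_0^\pi\frac{z\,e^{-m(1-\varepsilon\cos\vartheta)}}{1-\varepsilon\cos\vartheta}\dd\vartheta .
\]
We have
\[
\partial_mG=-ze^{-m}I_0(m\varepsilon),\qquad\partial_\varepsilon G=\frac mze^{-m}\big(I_1(m\varepsilon)+\varepsilon I_0(m\varepsilon)\big).
\]
The first identity is immediate. In the second, both sides vanish at $m=0$, and both have $m$-derivative $z^{-1}e^{-m}(\varepsilon I_0-z^2mI_1)$. With $m=x/\varphi$, the chain rule gives
\[
\frac{\mathrm d}{\mathrm db}F_z(x)=\varepsilon me^{-m}I_0(m\varepsilon)\big(y-\mathcal J(x\varepsilon/\varphi)\big).
\]
We show below that $y<1$. So we may define $u:=\mathcal J^{-1}(y)$ and $x_c(b):=u\varphi/\varepsilon$, and the derivative has the sign of $x_c(b)-x$. It suffices to prove that $x_c$ is strictly increasing. Indeed, $b\mapsto F_z(x)$ is then strictly monotone, or it strictly decreases and then strictly increases.

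\emph{Two inequalities.} We claim that
\begin{equation}\label{eq:two}
y\le e^{-\ell/3},\qquad v\ge\frac{2\mathcal J(v)}{1-\mathcal J(v)^4}\quad(v>0).
\end{equation}
Put $w:=2\ell/3$. Differentiation shows that $\sinh b+\frac13\sinh^3b\ge b\cosh b$. This is equivalent to $(b\coth b)'\ge\frac23\tanh b$, so $b/z\ge1+w$. Therefore
\[
\frac{\mathrm d\varphi}{\mathrm d\ell}=\frac{\varepsilon^2b}z\ge e^{-3w}(1+w)\ge e^{-w}(1-w)=\frac{\mathrm d}{\mathrm d\ell}\big(\ell e^{-2\ell/3}\big).
\]
Integration gives $\varphi\ge\ell e^{-2\ell/3}$, which is the first claim.

The second claim holds strictly for small $v$, since $\mathcal J(v)=\frac v2-\frac{v^3}{16}+O(v^5)$. At a first point of equality, the differential equation gives $\mathcal J'=(1-\mathcal J^2)^2/2$. The derivative of $2\mathcal J/(1-\mathcal J^4)$ at that point is then $(1+3\mathcal J^4)/(1+\mathcal J^2)^2<1$, which is impossible.

\emph{Monotonicity of $x_c$.} Put
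\[
\Pi:=\frac{\mathrm d\ln(\varphi/\varepsilon)}{\mathrm d\ell}=\frac{1+\varepsilon y}{1-\varepsilon^2},\qquad E:=\frac{u\mathcal J'(u)}{\mathcal J(u)}=\frac{u(1-y^2)}y-1>0 .
\]
Since $\frac{\mathrm d\ln y}{\mathrm d\ell}=\frac1\ell-\Pi$, we have
\[
\frac{\mathrm d\ln x_c}{\mathrm d\ell}=\Pi+\frac{1/\ell-\Pi}E=\frac{1-\ell\,\Pi(1-E)}{\ell E}.
\]
The second inequality in \eqref{eq:two} gives $1-E\le2y^2/(1+y^2)$. Using the first one next,
\[
\ell\,\Pi(1-E)\le\frac{2y^2}{1+y^2}\cdot\frac{\ell(1+\varepsilon y)}{1-\varepsilon^2}\le\frac{\ell\cosh(2\ell/3)}{\sinh\ell\,\cosh(\ell/3)}=\frac{3w\cosh w}{\sinh2w+\sinh w}<1 .
\]
The last step compares Taylor coefficients: $3(2j+1)\le2^{2j+1}+1$ for $j\ge0$, strictly for $j\ge2$. Hence $x_c$ is strictly increasing. \qed

\section{Proof of Lemma \ref{lem:chang}}

Let $W(\mathbf x):=\sum_{i:|z_i|<1}(x_i-z_i)\artanh z_i$. On the support of $P$, which contains $A$, we have $\mathrm dP/\mathrm d\mu=\exp(\sum_i\varphi(z_i)+W)$. Also $W$ has mean zero on $A$. Hence
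\[
e^{-\TC}=\E_P[1_Ae^{-W}]=\E_P[1_A(1+W)e^{-W}]\le\E_P\big[[1+W]^+e^{-W}\big].
\]
The function $[1+w]^+e^{-w}$ has integral $e$ and total variation $2$.

For $0<\delta\le\frac12$, put $v:=\sum_{|z_i|\le\delta}z_i^2$. Under $P$, the terms of $W$ with $|z_i|\le\delta$ are independent, centered and $O(\delta)$, with total variance $(1+O(\delta^2))v$. If $v>0$, the Berry--Esseen theorem shows that the distribution function of their sum is within $O(\delta/\sqrt v)$ of the Gaussian one. Conditioning on the other terms, we obtain
\begin{equation}\label{eq:be}
2\pi v\,e^{-2\TC-2}\le1+C\delta .
\end{equation}

Put $B:=\sum_iz_i^4$. Then $\sum_i\varphi_s(z_i)\le L-\TC-sB/12$ and $L\le\TC+v/2+CB/\delta^2$. Therefore
\begin{equation}\label{eq:E}
e^{2\mathcal E_s(A)}\le e^{-sB/6}\,4\pi Le^{-2\TC-2}\le e^{-sB/6}\Big(1+C\delta+C\big(\TC+B/\delta^2\big)e^{-2\TC}\Big).
\end{equation}
For $\delta=\frac12$ the right side is at most $C(1+B)e^{-sB/6}\le C'/s$. This proves the first claim.

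For the second claim, fix $s$ and consider sets with $L\to\infty$ and $\mathcal E_s(A)\ge0$. The last bound shows that $B$ stays bounded. For fixed $\delta$ it follows that $\TC+v/2\to\infty$, and then $\TC\to\infty$ by \eqref{eq:be}. So \eqref{eq:E} gives $\limsup e^{2\mathcal E_s(A)}\le1+C\delta$. Let $\delta\to0$. \qed

\section{Proof of Lemma \ref{lem:linear}}

By changing signs of coordinates, assume that all $z_i\ge0$. We choose small constants $r_0$, $\Delta_0\le r_0/2$ and $c$, in this order, and then take $p$ small.

\emph{Case 1: $\Delta+R\le r_0$.} Let $S':=\P(\Y\in A\mid N\cap K=\emptyset)$. If $i\in N$, passing to the $i$th marginal in \eqref{eq:overlap} gives $\P(\Y\in A\mid N)\le2\beta_i$. So, by \eqref{eq:K},
\begin{equation}\label{eq:split}
S_p(A)\le(1-p)^{|K|}S'+2p\sum_{i\in K}\beta_i\le Q\Big(e^{(\gamma/p)(\Delta+R'-R'')}S'+\frac{R''}2\Big).
\end{equation}
We bound $S'$ in two ways. First, every section of $A$ obtained by fixing the coordinates in $K$ has measure at most $2^{|K|}e^{-L}$. Hence \eqref{eq:sse} gives
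\begin{equation}\label{eq:S1}
\ln S'\le-(\Delta+R'-R'');
\end{equation}
this is trivial when the right side is positive.

For the second bound, let $N$ now be a $p$-random subset of $K^c$. For $i\notin K$, define $\vartheta_i\in[0,\frac\pi2]$ by $\sin\vartheta_i=z_i/(1-2\beta_0)$. Put $g(N,\mathbf x):=\sin(\sum_{i\in N}\vartheta_ix_i)$, which changes sign when the coordinates in $N$ are flipped. Using $\min\{a,b\}\le\frac{1-g}2a+\frac{1+g}2b$ in \eqref{eq:overlap}, we get $S'\le1-\E_\nu g$. Here and below, expectations include $N$.

Since $\vartheta_i=O(z_i)$ and $\kappa\varphi(z_i)\le z_i^2\le2\varphi(z_i)$,
\begin{align*}
\E_Pg&=\operatorname{Im}\prod_{i\notin K}\big(1+p(\cos\vartheta_i-1+\mathrm iz_i\sin\vartheta_i)\big)\ge(1+2\beta_0)\kappa R'-O(R'^2),\\
\E_Pg^2&\le p\sum_{i\notin K}\vartheta_i^2+\Big(p\sum_{i\notin K}\vartheta_iz_i\Big)^2=O(R').
\end{align*}
By data processing, the two laws of $(N,\X_N)$ have relative entropy at most $\Xi$. For $0<a\le1$, the variational formula for relative entropy gives
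\[
-a\,\E_\nu g\le\Xi+\ln\E_Pe^{-ag}\le\Xi-a\,\E_Pg+a^2\E_Pg^2 .
\]
Choosing $a$ and $r_0$ small in terms of $\beta_0$, we obtain
\begin{equation}\label{eq:S2}
\ln S'\le S'-1\le-(1+\beta_0)\kappa R'+\Xi/a .
\end{equation}

Average \eqref{eq:S1} and \eqref{eq:S2} with weights $\eta:=\beta_0/2$ and $1-\eta$. Note that $(1-\eta)(1+\beta_0)\ge1$, and that $\kappa\le\gamma/p\le\kappa+\eta/2$ for small $p$. So the first term in the parentheses in \eqref{eq:split} is at most $e^w$, where
\[
w:=(\kappa-\tfrac\eta2)\Delta-\tfrac\eta2R'-R''+\Xi/a .
\]
Since $\Xi\le\Delta$, we have $|w|=O(\Delta+R)$. For small $r_0$ it follows that $e^w\le1+w+\frac\eta4(\Delta+R)$. Thus
\[
S_p(A)/Q\le1+(\kappa-\tfrac\eta4)\Delta-\tfrac\eta4R+\Xi/a .
\]

\emph{Case 2: $\Delta+R>r_0$ and $\Delta<\Delta_0$.} Here $R\ge r_0/2$. By Lemma \ref{lem:ends} and $Z_2<Z_*$, the continuous function $\psi(z):=-\kappa-Z_2^{-1}\ln F_z(Z_2)$ is positive on $[0,1)$, and $\psi(1)=0$. Proposition \ref{prop:prod} with $x=Z_2$ gives
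\[
S_p(A)\le\exp\Big(-\kappa(Z-\Delta)-p\sum_i\varphi(z_i)\psi(z_i)\Big)+\sqrt{2\Delta}.
\]
Choose $z_0\in(1-2\beta_0,1)$ such that $\ln2-\varphi(z)\le\frac{r_0}{4Z_2}\varphi(z)$ for $z\ge z_0$. The coordinates with $z_i\ge z_0$ contribute at most $r_0/4$ to $R$. Hence $p\sum_{z_i<z_0}\varphi(z_i)\ge r_0/4$. With $c_1:=\frac{r_0}4\min_{[0,z_0]}\psi>0$, we get
\[
S_p(A)/Q\le e^{\kappa\Delta_0-c_1+O(p)}+\sqrt{2\Delta_0}/c_0 .
\]
For small $\Delta_0$, $c$ and $p$, this is at most $1-cZ_2\le1-cR$.

\emph{Case 3: $\Delta\ge\Delta_0$.} Take $c\le\Delta_0/(2Z_2)$. Proposition \ref{prop:window} gives $S_p(A)/Q\le1+o(1)\le1+\Delta-cR$. This suffices, since $\kappa-c\ge1$. \qed

\end{document}
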